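\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ec}{ec}
\DeclareMathOperator{\GL}{GL}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
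\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\scrR}{\mathscr{R}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\git}{/\!\!/}
\newcommand{\RG}{\mathbf{R}\Gamma}

\begin{document}
\title[The Artin Component in Arbitrary Type]{The Artin Component and Simultaneous Resolution via Reconstruction Algebras of Arbitrary Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper constructs the Artin component of every complex rational surface singularity as an affine quotient of a scheme of quiver representations. The equations are read off from any minimal polynomial choice of certain relations of the reconstruction algebra, and the identification is scheme-theoretic. The quiver alone suffices precisely for cyclic quotients. The stability parameters that give a simultaneous resolution are then determined: they form one Weyl group orbit of chambers, and every simultaneous resolution of the family occurs. For $\C^2/H$, with $H\leq\GL(2,\C)$ any small finite group, the construction is global. It contains those of Kronheimer, Cassens--Slodowy and Makonzi.
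\end{abstract}
\maketitle

\section{Introduction}
Every rational surface singularity has a distinguished noncommutative resolution, its reconstruction algebra, and a distinguished family of deformations, its Artin component. For cyclic quotients, Makonzi \cite{M1} obtained the second from the first by invariant theory, and suggested that this should be part of a much more general picture. This paper gives the construction for all rational surface singularities.

\subsection{Motivation and Background}\label{background}
Let $X=\Spec R$ be a complete local rational surface singularity, with minimal resolution $Y$. The base of the semiuniversal deformation of $Y$ is the formal neighbourhood $\mathrm{H}^1$ of zero in $H^1(Y,T_Y)$. Taking global functions blows this family down to a deformation
\[
Art\to\mathrm{H}^1
\]
of $X$, whose general fibre is smooth. By Artin \cite{A3}, $\mathrm{H}^1$ maps finitely onto a component of the semiuniversal base of $X$. By Wahl and Lipman \cite{Wa,L2} this component is $\mathrm{H}^1/W$, where $W$ is the Weyl group of the configuration of $(-2)$-curves in $Y$. As in \cite{M1}, we call the family $Art$ the Artin component.

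For Kleinian singularities, Kronheimer \cite{Kr} and Cassens--Slodowy \cite{CS} obtain $Art$ and its simultaneous resolutions from representations of the McKay quiver; see also Crawley-Boevey--Holland \cite{CH}. Riemenschneider \cite{Ri} applied the McKay quiver to cyclic subgroups of $\GL(2,\C)$. For the same groups, Makonzi \cite{M1} showed that $Art$ is the affine quotient attached to the quiver of the reconstruction algebra, with no relations imposed. He also showed that one particular stability parameter gives a simultaneous resolution, and that other generic parameters may fail to do so. In \cite{M2} he constructed a simultaneous resolution for a family of determinantal singularities, where one relation has to be retained. Both papers use explicit charts, and in both the fundamental cycle is reduced.

The closest general results are due to Karmazyn. In \cite{K2} he lifts the tilting bundle on $Y$ to the semiuniversal deformation, and so obtains a deformation of the reconstruction algebra. In \cite{K1} he recovers varieties such as $Y$ as moduli of representations of their tilting algebras. There the geometric family is the input. Here it is the output: we say how to deform the relations using only the undeformed algebra, and we compute the resulting ring of invariants.

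\subsection{Main Results}
Let $Q$ be the quiver of the reconstruction algebra $A$, recalled in \S\ref{recon}. It has a vertex $i$ for each exceptional curve $E_i$, and an extended vertex $0$. Write $E_i^2=-b_i$, let $\sum z_iE_i$ be the fundamental cycle, and set $\delta=(1,z_1,\dots,z_n)$ and $G=\prod_i\GL(\delta_i)$.

Take a minimal set of relations for $A$, and discard those from $0$ to $0$. The remaining relations $r_\rho$ are called \emph{essential}, and they can be chosen to be polynomials in the arrows. Among them are $b_i-1$ \emph{loops} at each vertex $i\neq0$, and the others start at $0$. Their Jacobian matrix has a finite dimensional cokernel. It has a basis given by one constant for each loop, together with elements $s_1,\dots,s_\ell$ without constant term (see \S\ref{jacobian}). Let $\Delta$ be the affine space with coordinates $\lambda_\rho$, one for each loop, and $\tau_1,\dots,\tau_\ell$. Define $\Rep_\Delta\subseteq\Rep(\C Q,\delta)\times\Delta$ by the matrix equations
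\begin{equation}\label{deformed}
r_\rho+\sum_{k=1}^{\ell}\tau_ks_{k,\rho}=
\begin{cases}\lambda_\rho\,\mathrm{Id}&\text{if $r_\rho$ is a loop,}\\ 0&\text{otherwise.}\end{cases}
\end{equation}
Set $\cX=\Rep_\Delta\git G$, with origin $o$ and projection $\pi\colon\cX\to\Delta$.

\begin{theorem}[{\ref{main1}}]\label{intro1}
For every rational surface singularity, $\pi$ is flat at $o$, and its completion at $o$ is isomorphic to $Art\to\mathrm{H}^1$.
\end{theorem}

No passage to a reduced subscheme or to a component is needed, even though $\Rep_\Delta$ can fail to be equidimensional (Remark~\ref{reducible}). The main new ingredient is that the discarded relations follow from trace identities. This is proved using Hochschild homology, and ultimately comes from the exactness of holomorphic $2$-forms near the exceptional curves.

For cyclic quotients the equations \eqref{deformed} merely define the $\lambda_\rho$, so $\cX=\Spec\scrR^G$, where $\scrR=\C[\Rep(\C Q,\delta)]$. This is the situation of \cite{M1}, and it occurs in no other case.

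\begin{theorem}[{\ref{main2}}]
The completion of $\Spec\scrR^G$ at the origin is the total space of a deformation of $X$ over a smooth base if and only if $X$ is a cyclic quotient singularity.
\end{theorem}

For a stability parameter $\theta$, consider the composition
\[
\phi_\theta\colon\ \cY_\theta=\Rep_\Delta\git_\theta G\longrightarrow\cX\xrightarrow{\ \pi\ }\Delta .
\]
A \emph{simultaneous resolution} of $\pi$ is a proper morphism $\cY'\to\cX$, with $\cY'$ smooth over $\Delta$, which is the minimal resolution on each fibre. The group $W$ acts on stability parameters. Let $C$ be the cone where $\theta_i>0$ for all $i\ne0$.

\begin{theorem}[{\ref{main3}}]\label{intro3}
For every rational surface singularity and every $\theta$, generic or not, the following are equivalent near $o$.
\begin{enumerate}
\item $\phi_\theta$ is smooth.
\item $\cY_\theta\to\cX$ is a simultaneous resolution.
\item $\theta\in wC$ for some $w\in W$.
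\end{enumerate}
This gives a bijection between $W$ and the simultaneous resolutions of $\pi$ near $o$, up to isomorphism over $\cX$.
\end{theorem}

For quotient singularities the parameters $\tau$ are absent, and there is no need to work near $o$.

\begin{cor}[{\ref{quotient}}]
Let $H\leq\GL(2,\C)$ be a nontrivial small finite group, and choose homogeneous relations. Then $\Rep_\Delta$ is the scheme of representations on which the essential loops act as scalars and the other essential relations vanish. The morphism $\pi$ is flat with central fibre $\C^2/H$, and $\cY_\theta\to\cX$ is a simultaneous resolution if and only if $\theta\in\bigcup_{w\in W}wC$.
\end{cor}

Section~\ref{prelim} fixes notation. Section~\ref{repvar} proves the trace identities and computes the invariants of the central fibre. Section~\ref{artin} constructs the Artin component, and Section~\ref{simres} varies the stability parameter.

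\subsection*{Conventions}
The ground field is $\C$. Paths and morphisms of bundles are composed from left to right, so representations are right modules. Tail and head are written $t$ and $h$. A statement holds \emph{near $o$} if it holds over some Zariski open neighbourhood of $o$ in $\cX$.

\section{Preliminaries}\label{prelim}
This section collects the facts on rational singularities and their reconstruction algebras that are used below.

\subsection{Cycles and Combinatorics}
Write $E=E_1+\dots+E_n$, and $i\sim j$ if $E_i$ and $E_j$ are distinct and meet. The dual graph is a tree, whose valencies are written $v_i$. It is a chain precisely when $X$ is a cyclic quotient. For $D$ in the lattice $L=\bigoplus\Z E_i$, set
\[
\kappa(D)=K_Y\cdot D,\qquad \chi(D)=-\tfrac12\bigl(D^2+\kappa(D)\bigr),
\]
so that $\kappa(E_i)=b_i-2\geq0$. The group $W$ is generated by the reflections $D\mapsto D+(D\cdot E_i)E_i$ with $b_i=2$. It fixes $\kappa$.

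The fundamental cycle $Z=\sum z_iE_i$ is the least $D>0$ with $D\cdot E_i\leq0$ for all $i$. Put $m=-Z^2\geq2$. By \cite{A1}, $\chi(D)\geq1$ for all $D>0$, $\chi(Z)=h^0(\cO_Z)=1$, and $(R,\fm)$ has embedding dimension $m+1$. Nef line bundles on $Y$ are globally generated \cite[12.1]{L1}, and so have no $H^1$. This applies to $\omega=\omega_Y$ and to $\omega(-Z)$. Set
\[
m_i=-Z\cdot E_i,\qquad p_i=\max(m_i-b_i+2,0),\qquad q_i=\max(b_i-2-m_i,0),
\]
and $p=\sum z_ip_i$, $q=\sum z_iq_i$. Then
\begin{equation}\label{pq}
\textstyle\sum z_im_i=m,\qquad p-q=2\chi(Z)=2.
\end{equation}

\subsection{The Reconstruction Algebra}\label{recon}
By Wunram and Van den Bergh \cite{Wu,VdB}, there is a globally generated tilting bundle $V=\bigoplus_{i=0}^nV_i$ on $Y$, where $V_0=\cO_Y$, and for $i\geq1$ the bundle $V_i$ is indecomposable of rank $z_i$, with degree one on $E_i$ and degree zero on the other curves. The reconstruction algebra is $A=\End_Y(V)$. It is a finite $R$-algebra with $e_0Ae_0=R$, and
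\[
\Phi=\RG(V\otimes-)\colon D^b(\operatorname{coh}Y)\to D^b(\operatorname{mod}A)
\]
is an equivalence. The simple modules are $S_0=\Phi(\omega_Z[1])$ and $S_i=\Phi(\cO_{E_i}(-1))$.

Write $A=F/I$, where $F$ is the completed path algebra of $Q$, with arrow ideal $J$, and $I\subseteq J^2$. A \emph{minimal set of relations} is a lift of bases of the spaces $e_i\bigl(I/(JI+IJ)\bigr)e_j$ to the $e_iIe_j$. It generates $I$ as a closed ideal.

\begin{theorem}[Wemyss {\cite[\S3]{We}}]\label{counts}
For distinct $i,j\geq1$, the numbers of arrows and of minimal relations are
\[
\begin{array}{c|ccccc}
&i\to j&i\to i&0\to i&i\to0&0\to0\\ \hline
\textup{arrows}&E_i\cdot E_j&0&p_i&m_i&0\\
\textup{relations}&0&b_i-1&q_i&0&m-1
\end{array}
\]
\end{theorem}

\begin{definition}
The relations in a minimal set whose head is not $0$ are called \emph{essential}. They are written $r_\rho$, for $\rho\in Q_2$.
\end{definition}

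Since $\sum_{i\neq j}z_iz_jE_i\cdot E_j=\sum b_iz_i^2-m$, Theorem~\ref{counts} and \eqref{pq} give
\begin{equation}\label{count}
\sum_{a\in Q_1}\delta_{t(a)}\delta_{h(a)}-\sum_{\rho\in Q_2}\delta_{t(\rho)}\delta_{h(\rho)}
=\Bigl(\sum b_iz_i^2+p\Bigr)-\Bigl(\sum(b_i-1)z_i^2+q\Bigr)=2+\sum z_i^2.
\end{equation}

\subsection{Stability}
Identify $L$ with the dimension vectors that vanish at $0$. For a complex $\cF$ supported on $E$, let $c_1(\cF)\in L$ be the alternating sum of the cycles of its cohomology sheaves. By Riemann--Roch, $\Phi(\cF)$ has dimension vector $\chi(Y,\cF)\delta+c_1(\cF)$. For two such complexes,
\begin{equation}\label{serre}
\begin{gathered}
\Ext^k(\cF,\cF')\cong\Ext^{2-k}(\cF',\cF\otimes\omega)^*,\\
\textstyle\sum_k(-1)^k\dim\Ext^k(\cF,\cF')=-c_1(\cF)\cdot c_1(\cF').
\end{gathered}
\end{equation}

A stability parameter is an integral linear form $\theta$ on dimension vectors with $\theta(\delta)=0$, or equivalently a linear form on $L$. Thus $W$ acts on parameters, and $\kappa$ is a parameter lying in the closure of $C$. Following King \cite{Ki}, a module $N$ with $\theta(N)=0$ is semistable if $\theta\geq0$ on its submodules, and stable if $\theta>0$ on the proper nonzero ones. These notions also make sense for real $\theta$. A stable module is a \emph{brick}, meaning that $\End(N)=\C$.

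\begin{lemma}\label{sheaves}
Let $N=\Phi(\cF)$ be a $\theta$-semistable $A$-module of dimension vector $\delta$.
\begin{enumerate}
\item If $\theta\in C$, then $\cF\cong\cO_y$ for a closed point $y\in E$.
\item If $\theta=\kappa$, then $\cF\otimes\omega\cong\cF$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $N$ is an iterated extension of simples, $\cF$ is supported on $E$ and has only two cohomology sheaves, $\cH^{-1}$ and $\cH^0$. As $c_1(\cF)=0$, they have the same cycle $D\geq0$. Coherent sheaves on $Y$ have no $H^2$, so the hypercohomology spectral sequence degenerates. It shows that $H^0(V\otimes\cH^{-1})=0$, and that $\Phi(\cH^{-1}[1])$ is a submodule of $N$. Hence $\theta(D)\leq0$.

In (1) this forces $D=0$. Then $\cH^{-1}$ has finite length and no sections, so it vanishes, and $\cH^0$ has length one. In (2) it forces $\cF$ to be supported on $(-2)$-curves and finitely many points. Since $\omega$ is globally generated and has degree zero on these curves, a general section of $\omega$ has no zero on this support.
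\end{proof}

\section{The Representation Variety}\label{repvar}
This section shows that in dimension $\delta$ the essential relations imply all the others, and that the resulting ring of invariants is $R$.

\subsection{Hochschild Homology}
By \cite[3.8]{A2}, $R$ is the completion of an affine surface $\Spec R^\circ$ at its unique singular point, which we also call $\fm$. Let $Y^\circ$ be its minimal resolution. After passing to an \'etale neighbourhood, there are curves meeting $E$ transversally in a single point of each $E_i$. The construction of \cite[\S3]{VdB} then gives a tilting bundle $V^\circ=\bigoplus V_i^\circ$ on $Y^\circ$ which pulls back to $V$. Put $\Lambda=\End(V^\circ)$, a dense subalgebra of $A$. The sheaf $T_Y$ always means the pullback of the tangent sheaf of a finite type model.

We use the following comparison. By Keller \cite{Ke1,Ke2}, the mixed complex of $\Lambda$ is quasi-isomorphic to that of the category of perfect complexes on $Y^\circ$, and hence to the derived global sections of the sheaf of mixed complexes of $\cO_{Y^\circ}$. By the Hochschild--Kostant--Rosenberg theorem, this sheaf is quasi-isomorphic to $(\Omega^\bullet,0,d)$; see \cite{Wei}, and compare \cite{BH}. The induced maps on Hochschild homology over $\C$ are $R^\circ$-linear. Since $H^1(\omega)=0$, this gives
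\begin{equation}\label{HKR}
\HH_0(\Lambda)\cong R^\circ\oplus H^1(\Omega^1),\qquad \HH_1(\Lambda)\cong H^0(\Omega^1),\qquad \HH_2(\Lambda)\cong H^0(\Omega^2),
\end{equation}
where cohomology is taken on $Y^\circ$, and Connes' operator $B\colon\HH_1\to\HH_2$ corresponds to $d$. The next lemma records two standard properties of rational singularities.

\begin{lemma}\label{forms}
On $Y^\circ$, we have $h^1(\Omega^1)=n$ and $H^0(\Omega^2)=dH^0(\Omega^1)+\fm H^0(\Omega^2)$.
\end{lemma}
\begin{proof}
Let $U$ be the preimage of a small Stein neighbourhood of the singular point, chosen to retract onto $E$. Since $H^1(U,\cO)=H^1(U,\Omega^2)=0$, and there is no higher coherent cohomology, the holomorphic Hodge to de Rham spectral sequence gives
\[
0\to H^0(U,\Omega^2)/dH^0(U,\Omega^1)\to H^2(U,\C)\to H^1(U,\Omega^1)\to0 .
\]
A class in $H^2(U,\C)\cong\C^n$ is determined by its integrals over the $E_i$, and these vanish for a holomorphic $2$-form. So the left term is zero, and the right term has dimension $n$. By relative GAGA, $h^1(Y^\circ,\Omega^1)=n$. Moreover an algebraic $2$-form is $d\alpha$ for some holomorphic $\alpha$, and approximating $\alpha$ modulo $\fm^2$ by an algebraic form proves the second claim.
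\end{proof}

Let $\epsilon\colon A\to\C$ be the character of $S_0$, and let $\C_\epsilon$ be the corresponding one-dimensional bimodule.

\begin{lemma}\label{tor}
The map $\HH_2(\Lambda)\to\HH_2(\Lambda,\C_\epsilon)$ induced by $\epsilon$ is surjective.
\end{lemma}
\begin{proof}
We drop the superscript $\circ$ from $Y$ and $V$ in this proof. Let $\iota\colon Y\to Y\times Y$ be the diagonal. The functor $\Psi=\RG\bigl(-\otimes(V^\vee\boxtimes V)\bigr)$ is an equivalence from the derived category of $Y\times Y$ to that of $\Lambda$-bimodules, with inverse $-\otimes^{\mathbf L}_{\Lambda^e}(V\boxtimes V^\vee)$. As $\RG\,\iota^*(V\boxtimes V^\vee)=\Lambda$, there is a natural isomorphism $\Psi(\cK)\otimes^{\mathbf L}_{\Lambda^e}\Lambda\cong\RG(\mathbf L\iota^*\cK)$. Since $\mathbf L\iota^*\cK\cong\iota^!\cK\otimes\omega[2]$, we obtain
\[
\HH_2(\Lambda,\Psi\cK)\cong\mathbb H^0(Y,\iota^!\cK\otimes\omega),\qquad \Hom(\iota_*\cO_Y,\cK)\cong\mathbb H^0(Y,\iota^!\cK),
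\]
both naturally in $\cK$.

Now $\Lambda=\Psi(\iota_*\cO_Y)$. By duality on $Z$, the complex $\RG(V^\vee|_Z)$ is the dual of $S_0$, so $\C_\epsilon=\Psi(\cK_0)$ for $\cK_0=\cO_Z\boxtimes\omega_Z[1]$. The complexes $\iota^!\iota_*\cO_Y$ and $\iota^!\cK_0$ have no cohomology in negative degrees. Their cohomology sheaves in degree zero are respectively $\cO_Y$ and
\[
\mathcal{T}or_1(\cO_Z,\omega_Z)\otimes\omega^{-1}\cong\omega_Z(-Z)\otimes\omega^{-1}\cong\cO_Z.
\]
Thus $\epsilon$ induces a map $\cO_Y\to\cO_Z$. By the second isomorphism above, on global sections it sends $1$ to $\epsilon\neq0$. As $H^0(\cO_Z)=\C$, it is a nonzero multiple of the restriction map. By the first isomorphism, the map in the statement is therefore a nonzero multiple of $H^0(\omega)\to H^0(\omega|_Z)$. This is surjective because $H^1(\omega(-Z))=0$.
\end{proof}

Let $\fa\subset A$ and $\ff\subset F$ be the kernels of $\epsilon$. Square brackets denote the linear span of commutators.

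\begin{prop}\label{commutators}
With notation as above,
\begin{enumerate}
\item $\Lambda=R^\circ e_0+\sum_{i\geq1}\C e_i+[\Lambda,\Lambda]$;
\item $I\subseteq[F,F]+\ff I+I\ff$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) The trace on $V^\circ$ gives a map $\HH_0(\Lambda)\to R^\circ$, which is split by $R^\circ e_0$. By \eqref{HKR} the source has rank one, so the kernel is its torsion submodule $H^1(\Omega^1)$. Hence $\HH_0(\Lambda)/R^\circ e_0$ has dimension $n$, by Lemma~\ref{forms}. Taking traces on $S_1,\dots,S_n$ shows that $e_1,\dots,e_n$ are linearly independent in this quotient.

(2) The map of Lemma~\ref{tor} kills $\fm\HH_2(\Lambda)$. By \eqref{HKR} and Lemma~\ref{forms}, the composition
\begin{equation}\label{composite}
\HH_1(\Lambda)\xrightarrow{B}\HH_2(\Lambda)\to\HH_2(\Lambda,\C_\epsilon)
\end{equation}
is therefore surjective. By flatness of completion and the normalised bar complex, its target is
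\[
\operatorname{Tor}_2^A(\C_\epsilon,\C_\epsilon)=\ker(\fa\otimes_A\fa\to\fa).
\]
In the normalised Hochschild complex, $B(x\otimes y)=1\otimes x\otimes y-1\otimes y\otimes x$. Writing $x'=x-\epsilon(x)$, the map \eqref{composite} thus sends a cycle $\sum x_l\otimes y_l$ to $\sum(x_l'\otimes y_l'-y_l'\otimes x_l')$.

Let $r\in I$. Since $I\subseteq J^2$, we can write $r$ as a finite sum $\sum f_kg_k$ with $f_k,g_k\in J\subseteq\ff$. Then $\sum f_k\otimes g_k$ defines an element of $\ker(\fa\otimes_A\fa\to\fa)$, which must equal some $\sum(x_l'\otimes y_l'-y_l'\otimes x_l')$. Lifting both factors to $\ff$ and multiplying gives a well-defined map $\fa\otimes_A\fa\to F/(\ff I+I\ff)$. Applying it shows that $r$ is a sum of commutators modulo $\ff I+I\ff$.
\end{proof}

\subsection{Invariants}
Write $P=\scrR^G$, and let $(\widehat P,\mathfrak p)$ be its completion at the origin. By \cite[Theorem 1]{LP}, $P$ is generated by traces of cycles. Modules of covariants are finitely generated graded $P$-modules, so each element of $e_iFe_j$ defines a $\delta_i\times\delta_j$ matrix over $\scrR\otimes_P\widehat P$. There is a continuous trace $\tr\colon F\to\widehat P$. Let $\mathfrak i$ be the intersection of $\widehat P$ with the ideal generated by the entries of the essential relations.

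The bundle $V$ is a family of representations over $Y$, which are nilpotent along $E$. It defines a local homomorphism $\psi\colon\widehat P/\mathfrak i\to H^0(\cO_Y)=R$.

\begin{theorem}\label{central}
We have $\tr(I)\subseteq\mathfrak i$, and $\psi\colon\widehat P/\mathfrak i\to R$ is an isomorphism.
\end{theorem}
\begin{proof}
Let $\mathfrak j$ be generated by $\mathfrak i$ and the traces of the $m-1$ relations at the vertex $0$. Ideals of $\widehat P$ are closed. Let $r$ be one of the minimal relations, and let $x\in F$. If $r$ is essential then $\tr(rx)\in\mathfrak i$. Otherwise, as $\delta_0=1$,
\[
\tr(rx)=\tr(r)\tr(e_0xe_0),
\]
and the second factor lies in $\mathfrak p$ whenever $x\in\ff$. By cyclicity and continuity of the trace,
\[
\tr(I)\subseteq\mathfrak j\qquad\text{and}\qquad\tr(\ff I+I\ff)\subseteq\mathfrak i+\mathfrak p\mathfrak j.
\]
Commutators have trace zero, so Proposition~\ref{commutators}(2) gives $\mathfrak j\subseteq\mathfrak i+\mathfrak p\mathfrak j$. By Nakayama's lemma, $\mathfrak j=\mathfrak i$.

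The trace therefore induces a continuous map $A\to\widehat P/\mathfrak i$. Its restriction $\sigma$ to $e_0Ae_0=R$ is a ring homomorphism, again because $\delta_0=1$, and $\psi(\sigma(x))=x$ for $x\in R$. In particular $\sigma(R)$ is a closed subring. By Proposition~\ref{commutators}(1) it contains the image of $\Lambda$, hence that of $A$, and so the traces of all cycles. Thus $\sigma$ is surjective, and $\psi$ is its inverse.
\end{proof}

\begin{cor}\label{redundant}
Consider a representation of $Q$ of dimension vector $\delta$ over a local Artinian $\C$-algebra with residue field $\C$, whose reduction is nilpotent. If it satisfies the essential relations, then it satisfies all the relations of $A$.
\end{cor}
\begin{proof}
A relation at $0$ is a $1\times1$ matrix, so it equals its trace, which lies in $\mathfrak i$.
\end{proof}

\subsection{The Jacobian}\label{jacobian}
For a path $x=a_1\cdots a_k$ and a perturbation $u=(u_a)_{a\in Q_1}$ of the arrows, put
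\[
\partial x(u)=\sum_j a_1\cdots a_{j-1}u_{a_j}a_{j+1}\cdots a_k.
\]
Extend this linearly and continuously in $x$, and set $\partial u=(\partial r_\rho(u))_{\rho\in Q_2}$. For a finite dimensional $A$-module $N$, this defines
\[
\partial_N\colon\bigoplus_{a\in Q_1}\Hom(N_{t(a)},N_{h(a)})\to\bigoplus_{\rho\in Q_2}\Hom(N_{t(\rho)},N_{h(\rho)}).
\]
With $V$ in place of $N$ it defines a map of vector bundles $\cC^1\to\cC^2$ on $Y$. On global sections it is the $R$-linear map
\[
\partial\colon C^1=\bigoplus_{a\in Q_1}e_{t(a)}Ae_{h(a)}\longrightarrow C^2=\bigoplus_{\rho\in Q_2}e_{t(\rho)}Ae_{h(\rho)}.
\]
Write $T$ for the cokernel. It plays the role of the Tjurina module of a complete intersection.

\begin{lemma}\label{submersion}
Let $N=\Phi(\cF)$ be a brick of dimension vector $\delta$ with $\cF\otimes\omega\cong\cF$. Then $\partial_N$ is surjective. In particular $\cC^1\to\cC^2$ is surjective, and $T$ is finite dimensional.
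\end{lemma}
\begin{proof}
By \eqref{serre}, $\Ext^2_A(N,N)$ is one-dimensional, the higher self-extensions vanish, and $\dim\Ext_A^1(N,N)=2$. By Corollary~\ref{redundant}, $\ker\partial_N$ is the space of first order deformations of the $A$-module structure on $N$. The trivial deformations form a subspace of dimension $\dim G-1=\sum z_i^2$. Hence $\dim\ker\partial_N=2+\sum z_i^2$, and $\partial_N$ is surjective by \eqref{count}.

This applies to $V|_y=\Phi(\cO_y)$ for each closed point $y$ of $Y$, so $\cC^1\to\cC^2$ is surjective. Then $T$ embeds in $H^1$ of the kernel, which has finite length.
\end{proof}

The next lemma is the usual Newton iteration for finite determinacy.

\begin{lemma}\label{polynomial}
The presentation of $A$ can be chosen so that all essential relations lie in $\C Q$.
\end{lemma}
\begin{proof}
Choose $c\geq1$ with $\fm^cC^2\subseteq\partial C^1$. The ideal $JI+IJ$ is closed and of finite codimension in $I$, so it contains $I\cap J^k$ for some $k>c$. Choose $k'\geq k$ such that $J^{k'}$ maps into $\fm^{k+c}A$. Let $r'=(r'_\rho)$ be obtained from $(r_\rho)$ by deleting all paths of length greater than $k'$.

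For $u\in C^1$, let $r'(u)\in C^2$ be the result of substituting $a+u_a$ for each arrow $a$. Then $r'(0)\in\fm^{k+c}C^2$. If $u\in\fm^kC^1$ and $u'\in\fm^lC^1$ with $l\geq k$, then
\[
r'(u+u')\equiv r'(u)+\partial u'\pmod{\fm^{l+c+1}C^2}.
\]
When $r'(u)\in\fm^{l+c}C^2$, we can choose such a $u'$ with $\partial u'=-r'(u)$. Iterating gives $u\in\fm^kC^1$ with $r'(u)=0$.

Lift each $u_a$ to $e_{t(a)}J^ke_{h(a)}$. Then $a\mapsto a+u_a$ defines an automorphism $g$ of $F$, and $g(r'_\rho)-r_\rho\in I\cap J^k\subseteq JI+IJ$. So the $r'_\rho$ are essential relations for the presentation $F\xrightarrow{g}F\to A$.
\end{proof}

From now on, fix any presentation whose essential relations lie in $\C Q$. Let $C^2_+\subset C^2$ consist of the elements without constant term. Since $I\subseteq J^2$, we have $\partial C^1\subseteq C^2_+$. Choose $s_1,\dots,s_\ell$, with components $s_{k,\rho}\in\C Q\cap J$, which give a basis of $C^2_+/\partial C^1$. Together with one idempotent for each loop, they give a basis of $T$. These choices define $\Delta$, $\Rep_\Delta$ and $\cX$, as in \eqref{deformed}.

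\section{The Artin Component}\label{artin}
This section identifies $\cX$ with the Artin component, and then determines when the equations \eqref{deformed} can be omitted.

\subsection{The Semiuniversal Deformation of the Resolution}
Since $G$ is linearly reductive, taking invariants commutes with restriction to $0\in\Delta$. By Theorem~\ref{central}, the completion of $\pi^{-1}(0)$ at $o$ is thus $X$. The points of $\Rep_\Delta$ over $o$ are nilpotent, so by Corollary~\ref{redundant} they are the $A$-modules of dimension vector $\delta$.

Fix $\vartheta\in C$, and write $\cY=\cY_\vartheta$ and $\phi=\phi_\vartheta$. A representation of dimension vector $\delta$ is $\vartheta$-semistable if and only if it is $\vartheta$-stable, if and only if it is generated at the vertex $0$. Hence $M=\Rep(\C Q,\delta)\git_\vartheta G$ is a smooth fine moduli space. Let $\cV=\bigoplus\cV_i$ be its tautological bundle, normalised by $\cV_0=\cO$. We use the same notation on $\cY\subseteq M\times\Delta$.

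Given Corollary~\ref{redundant}, the first part of the following is Karmazyn's theorem \cite{K1}. We include a short proof for our setting.

\begin{prop}\label{versal}
There is an isomorphism $Y\cong\cY\times_\cX X$, under which $V$ corresponds to $\cV$. Furthermore $\phi$ is smooth near $o$, and its Kodaira--Spencer map is an isomorphism
\[
T_0\Delta\cong T\cong H^1(Y,T_Y).
\]
\end{prop}
\begin{proof}
Since $V$ is globally generated and $H^0(V_i)=e_0Ae_i$, its fibres are generated at $0$. So $V$ defines a morphism $Y\to\cY\times_\cX X$ of projective $X$-schemes. By Lemma~\ref{sheaves}(1), it is bijective on closed points. By Corollary~\ref{redundant}, its differential at $y$ is the isomorphism $\Ext^1(\cO_y,\cO_y)\to\Ext^1_A(V|_y,V|_y)$ induced by $\Phi$. It is therefore a closed immersion. At each closed point, the local ring of the target has embedding dimension two and surjects onto a regular local ring of dimension two. Hence the morphism is an isomorphism.

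By Lemma~\ref{submersion}, the equations \eqref{deformed} have surjective differential in the arrow variables at each $V|_y$. So $\phi$ is smooth along $E$, and then near $o$ since $\cY\to\cX$ is proper. Moreover $\phi^{-1}(0)$ is, along $E$, the transverse zero locus in $M$ of the section $(r_\rho)$. This gives exact sequences on $Y$
\[
0\to\bigoplus_{i\geq1}\mathcal{E}nd(V_i)\to\cC^1\to T_M|_Y\to0,\qquad
0\to T_Y\to T_M|_Y\to\cC^2\to0,
\]
in which the composition $\cC^1\to\cC^2$ is $\partial$. As $V$ is tilting, the first sequence shows that $H^1(T_M|_Y)=0$ and that $C^1\to H^0(T_M|_Y)$ is surjective. The connecting map of the second therefore induces $T\cong H^1(T_Y)$.

Up to sign, the Kodaira--Spencer class of a family of zero loci is the image under this connecting map of the derivative of the section. The derivatives of \eqref{deformed} in the coordinates of $\Delta$ are, up to sign, the chosen basis of $T$.
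\end{proof}

In particular
\begin{equation}\label{ell}
\ell=h^1(T_Y)-\sum(b_i-1).
\end{equation}

\subsection{Blowing Down}
Let $\widehat\cO$ be the completed local ring of $\cX$ at $o$. For a coherent sheaf $\cE$ on a proper $\cX$-scheme, write $\widehat H^k(\cE)$ for its cohomology after base change to $\Spec\widehat\cO$. This is a finite $\widehat\cO$-module.

\begin{lemma}\label{basechange}
Let $\cY'\to\cX$ be proper and let $\cY'$ be flat over $\Delta$, both near $o$, with $\cY'\times_\cX X\cong Y$. If $\cE$ is a vector bundle on $\cY'$ with $H^1(\cE|_Y)=0$, then $\widehat H^0(\cE)$ is flat over $\C[[\lambda,\tau]]$, and its reduction modulo $(\lambda,\tau)$ is $H^0(\cE|_Y)$.
\end{lemma}
\begin{proof}
Rename the coordinates of $\Delta$ as $x_1,\dots,x_d$, and set $\cE_k=\cE/(x_1,\dots,x_k)\cE$. There are exact sequences
\[
0\to\cE_{k-1}\xrightarrow{x_k}\cE_{k-1}\to\cE_k\to0.
\]
By Nakayama's lemma and descending induction, $\widehat H^1(\cE_k)=0$ for all $k$. Hence $x_1,\dots,x_d$ is a regular sequence on $\widehat H^0(\cE)$, with quotient $H^0(\cE|_Y)$.
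\end{proof}

\begin{theorem}\label{main1}
For every rational surface singularity, $\pi$ is flat at $o$, and its completion at $o$ is isomorphic to $Art\to\mathrm{H}^1$.
\end{theorem}
\begin{proof}
By Proposition~\ref{versal}, $\cY$ induces a deformation of $Y$ with smooth base and bijective Kodaira--Spencer map. This is the semiuniversal deformation, so $Art=\Spec\widehat H^0(\cO_\cY)$. Consider the natural map
\[
\widehat\cO\to\widehat H^0(\cO_\cY).
\]
By Lemma~\ref{basechange}, its reduction modulo $(\lambda,\tau)$ is the isomorphism $\psi$ of Theorem~\ref{central}. So it is surjective, by Nakayama's lemma. Its target is flat over $\C[[\lambda,\tau]]$, so its kernel vanishes modulo $(\lambda,\tau)$, and hence is zero.
\end{proof}

\begin{remark}\label{algebra}
By Lemma~\ref{basechange}, $\mathcal A=\widehat H^0(\mathcal{E}nd\,\cV)$ is a flat deformation of $A$. It is the deformed reconstruction algebra of \cite{K2}. By Nakayama's lemma it is spanned over $\widehat\cO$ by paths. By flatness it is the quotient of $F[[\lambda,\tau]]$ by the closed ideal generated by \eqref{deformed} and by lifts of the $m-1$ relations at $0$.
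\end{remark}

\begin{remark}\label{reducible}
The scheme $\Rep_\Delta$ can behave much worse than its quotient. Consider a $(-b)$-curve $E_c$ meeting $b+1$ disjoint $(-2)$-curves. This graph is rational, with $z_c=2$ and all other $z_i=1$. Here $p_c=1$ and $m_c=b-1$, there are no other arrows at $0$, and $q=0$. At the points $V|_y$, the scheme $\Rep_\Delta$ is smooth of dimension $3b+7+\ell$. On the other hand, setting all arrows into $c$ and all $\lambda_\rho$ to zero gives a linear subspace of $\Rep_\Delta$ of dimension $4b+\ell$. For $b\geq8$ this is larger.
\end{remark}

\subsection{When the Quiver Suffices}
For a local ring, or a positively graded ring at its origin, write $\ec$ for the embedding dimension minus the dimension.

\begin{theorem}\label{main2}
The completion of $\Spec\scrR^G$ at the origin is the total space of a deformation of $X$ over a smooth base if and only if $X$ is a cyclic quotient singularity.
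\end{theorem}
\begin{proof}
The cyclic case is \cite{M1}; see also Example~\ref{known}. The total space of a deformation of $X$ over a smooth base has $\ec\leq\ec(R)=m-1$. So assume that the graph is not a chain, and in particular that $n\geq4$. We show that $\ec(P)>m-1$.

Since $(Z-E_i)\cdot E_j\leq0$ for $j\neq i$, minimality of $Z$ gives $(Z-E_i)\cdot E_i>0$. That is,
\begin{equation}\label{minimal}
\sum_{j\sim i}z_j>b_i(z_i-1).
\end{equation}
Let $Q'$ be obtained from $Q$ by deleting $0$, so that $Q'$ is the double of the dual graph. By \cite[Theorem 4]{LP}, it has a simple representation $N$ of dimension vector $Z$ provided $z_i\leq\sum_{j\sim i}z_j$ for all $i$. This holds by \eqref{minimal}.

\smallskip\noindent\emph{Step 1.}
Grade $P=\bigoplus P_k$ by the degree in the arrows leaving $0$, which equals the degree in the arrows entering $0$. Then $P_0$ is the ring of invariants of $\Rep(\C Q',Z)$. As $N$ is simple and $V|_y$ is a brick,
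\[
\dim P_0=\dim\Rep(\C Q',Z)-\sum z_i^2+1,\qquad \dim P\leq\dim\Rep(\C Q,\delta)-\sum z_i^2.
\]
So $\dim P\leq\dim P_0+p+m-1$. The representations of $Q$ which extend $N$ form a vector space $\C^p\times\C^m$. On it, $P_0$ restricts to constants. The paths in $Q'$ span every $\Hom(N_i,N_j)$, so $P_1$ restricts onto the space of all bilinear forms. Thus $P_1$ needs at least $pm$ generators over $P_0$, and
\begin{equation}\label{ec}
\ec(P)\geq\ec(P_0)+(p-1)(m-1).
\end{equation}
If $Z=E$, then $p_i=\max(2-v_i,0)$. So $p$ is the number of ends of the graph, which is at least three, and we are done. In general $p\geq2$ by \eqref{pq}. It remains to show that $\Spec P_0$ is singular when $Z\neq E$, since then it is singular at the origin.

\smallskip\noindent\emph{Step 2.}
The smooth quiver quotients are classified in \cite{Bo}, but a direct argument is short. If $Z\neq E$, there is a vertex $c$ with $v_c>b_c$. Then $v_c\geq3$ and $z_c\geq2$. Let $N'$ be a simple representation of $Q'$ of dimension vector $E$. Choose a second simple $N''$ and an integer $k\geq1$ as follows.
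\begin{itemize}
\item If $z_j\geq2$ for some $j\sim c$, let $N''$ have dimension vector $E_c+E_j$, and let $k=1$.
\item Otherwise let $N''=S_c$ and $k=z_c-1$. Here $v_c>2k$ by \eqref{minimal}.
\end{itemize}
By the Euler form of $Q'$, both $\Ext^1(N',N'')$ and $\Ext^1(N'',N')$ have dimension
\[
s=\sum_i(v_i-1)\dim N''_i\geq v_c-1>k.
\]
Add vertex simples to $N'\oplus(N'')^{k}$ to obtain a semisimple representation of dimension vector $Z$. By \cite[Theorem 5]{LP}, at this point $\Spec P_0$ is \'etale locally isomorphic to the quotient attached to the $\Ext^1$-quiver of the simple summands, at its origin. That quiver has a subquiver with two vertices, of dimensions $1$ and $k$, and $s$ arrows in each direction. The quotient for the subquiver is the variety of $s\times s$ matrices of rank at most $k$, which is singular at the origin. It is a retract of the quotient for the whole $\Ext^1$-quiver, and a retract of a smooth germ is smooth. Hence $\Spec P_0$ is singular.
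\end{proof}

\section{Simultaneous Resolution}\label{simres}
This section finds all the simultaneous resolutions of $\pi$, together with the stability parameters that produce them. Until \S\ref{groups}, all statements about $\cX$ are made near $o$.

\subsection{Smooth Models}
Let $\Sigma\subset\cX$ be the set of singular points of the fibres of $\pi$. By Theorem~\ref{main1} these fibres are normal surfaces, and as recalled in \S\ref{background} the general one is smooth. So $\Sigma$ is quasi-finite over $\Delta$, and $\dim\Sigma<\dim\Delta$.

\begin{lemma}\label{fibres}
Let $\cY'\to\cX$ be proper, with $\cY'$ smooth over $\Delta$ and $\cY'\times_\cX X\cong Y$. Then $\cY'$ is a simultaneous resolution. It is an isomorphism over $\cX\setminus\Sigma$, and the preimage of $\Sigma$ has codimension at least two.
\end{lemma}
\begin{proof}
Both spaces are flat over $\Delta$, so the closed set over which the morphism is not an isomorphism can be computed on fibres. It meets the central fibre only in $o$, so it is quasi-finite over $\Delta$. By semicontinuity, the fibres of $\cY'\to\cX$ have dimension at most one. Hence each fibre of $\cY'\to\Delta$ is a resolution. By Lemma~\ref{basechange}, the sections generating $\omega_Y$ lift, so $\omega_{\cY'/\Delta}$ is generated over $\cX$. Thus all these resolutions are minimal, and the remaining claims follow.
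\end{proof}

This applies to $\cY$. By Remark~\ref{algebra}, the paths span the full matrix algebra $\End_\C(\cV|_y)$ whenever $y$ lies over $\cX\setminus\Sigma$. So the representations over $\cX\setminus\Sigma$ are simple. Consequently, for \emph{every} $\theta$, the morphism $\cY_\theta\to\cX$ is an isomorphism over $\cX\setminus\Sigma$. On this open set the GIT polarisation of $\cY_\theta$ is a positive power of
\[
\cL_\theta=\bigotimes_{i\geq1}(\det\cV_i)^{\theta_i}.
\]
On $\cY$, the degree of $\cL_\theta$ on a cycle $D\in L$ is $\theta(D)$.

\begin{lemma}\label{lattice}
Let $g$ be an isometry of $L$ which preserves $\kappa$. Then there is $w\in W$ such that $\{gE_1,\dots,gE_n\}=\{wE_1,\dots,wE_n\}$.
\end{lemma}
\begin{proof}
The isometry preserves $\mathcal D=\{D\in L\mid\chi(D)=1,\ \kappa(D)\geq0\}$, which contains the $E_i$. Write $D\in\mathcal D$ as $D_+-D_-$, with $D_\pm$ effective and without common components. Then
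\[
1=\chi(D_+)+\chi(D_-)+\kappa(D_-)+D_+\cdot D_-.
\]
All terms are nonnegative, and $\chi\geq1$ on nonzero effective cycles. So either $D>0$, or else $D<0$ and $\kappa(D)=0$. In particular, the elements of $\mathcal D$ with $\kappa(D)=0$ are the classes of square $-2$ supported on the $(-2)$-curves. These are the roots of $W$.

Thus $g$ preserves this root system, and there is $w\in W$ such that $g'\colon D\mapsto w^{-1}(gD)$ preserves the positive roots. Then both $g'$ and its inverse take each $E_i$ to an effective cycle. An integer matrix with nonnegative entries, whose inverse has the same properties, is a permutation matrix.
\end{proof}

\begin{prop}\label{models}
Let $\cY'\to\cX$ be proper and an isomorphism over $\cX\setminus\Sigma$, with $\cY'$ smooth over $\Delta$. Then $\cY'$ is a simultaneous resolution, and each $\cL_\eta$ extends uniquely to a line bundle $\cL'_\eta$ on $\cY'$. There is a unique $w\in W$ such that
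\[
\cL'_\eta\text{ is ample over }\cX\iff\eta\in wC,
\]
and $w$ determines $\cY'$ up to isomorphism over $\cX$.
\end{prop}
\begin{proof}
Embed $\cX$ in affine space. Intersect it with a small closed ball about $o$, and with the preimage of a much smaller ball in $\Delta$, so that the boundary is transverse to the fibres and disjoint from $\Sigma$. By Ehresmann's theorem, the preimages of this set in $\cY$ and $\cY'$ are trivial bundles of manifolds with boundary. Over a general point of $\Delta$ they have the same fibre. So their central fibres are diffeomorphic, as oriented manifolds.

The central fibre of $\cY'$ is therefore a connected smooth surface with second Betti number $n$. It is a resolution with $n$ exceptional curves, so it is the minimal one. Now Lemma~\ref{fibres} applies, and since $\cY'$ is smooth the extensions $\cL'_\eta$ exist and are unique.

On second homology, the diffeomorphism induces an isometry $g$ of $L$. If line bundles $\cL$ on $\cY$ and $\cL'$ on $\cY'$ agree over $\cX\setminus\Sigma$, then they agree on the general fibre, so $\cL'\cdot D=\cL\cdot gD$ for all $D\in L$. Applied to the relative canonical bundles, this shows that $g$ preserves $\kappa$. Applied to $\cL_\eta$, it shows that $\cL'_\eta$ is ample near $o$ if and only if $\eta(gE_i)>0$ for all $i$. By Lemma~\ref{lattice}, this says that $\eta\in wC$. The cones $wC$ are disjoint, so $w$ is unique.

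Finally, let $j$ be the inclusion of $\cX\setminus\Sigma$ in $\cX$. The preimage of $\Sigma$ has codimension at least two, so $\cY'\cong\Proj\bigoplus_{k\geq0}j_*\cL_\eta^k$ for any $\eta\in wC$.
\end{proof}

\subsection{Variation of GIT}
The following lemma uses spherical twists \cite{ST}, in the role played by reflection functors in \cite{CH}.

\begin{lemma}\label{bricks}
Let $N$ be a finite dimensional $A$-module which is a brick, with $N_0=0$. Then $\eta(N)\neq0$ for every $w\in W$ and every real $\eta\in wC$.
\end{lemma}
\begin{proof}
Let $\mathcal B\subset L$ be the set of dimension vectors of such bricks. Elements of $C$ do not vanish on $\mathcal B\cup-\mathcal B$, so it suffices to show that this set is $W$-invariant. Fix $i$ with $b_i=2$. The reflection in $E_i$ negates the dimension vector of $S_i$, so let $N\not\cong S_i$. Then $\Hom(N,S_i)=0$ or $\Hom(S_i,N)=0$, since otherwise $N\twoheadrightarrow S_i\hookrightarrow N$ would be a nonzero endomorphism which is not invertible.

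By \eqref{serre}, $\Ext^k(S_i,N)\cong\Ext^{2-k}(N,S_i)^*$, and $S_i$ is spherical. The associated twist and its inverse are autoequivalences, which send $N$ to
\[
\operatorname{Cone}\bigl(\mathbf R\!\Hom(S_i,N)\otimes S_i\to N\bigr)\quad\text{and}\quad
\operatorname{Cone}\bigl(N\to\mathbf R\!\Hom(N,S_i)^*\otimes S_i\bigr)[-1].
\]
If $\Hom(N,S_i)=0$, then $\Ext^k(S_i,N)=0$ for $k\geq2$. The map $\Hom(S_i,N)\otimes S_i\to N$ is injective, so the first complex is a module. Dually, if $\Hom(S_i,N)=0$, the second is a module. In either case we obtain a brick, and by \eqref{serre} its dimension vector is the reflection of that of $N$.
\end{proof}

\begin{theorem}\label{main3}
For every $\theta$, the following are equivalent near $o$.
\begin{enumerate}
\item $\phi_\theta$ is smooth.
\item $\cY_\theta\to\cX$ is a simultaneous resolution.
\item $\theta\in wC$ for some $w\in W$.
\end{enumerate}
Sending $w$ to $\cY_\theta$, for any $\theta\in wC$, is a bijection from $W$ to the set of simultaneous resolutions of $\pi$ near $o$, up to isomorphism over $\cX$.
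\end{theorem}
\begin{proof}
By definition (2) implies (1). If (1) holds, then Proposition~\ref{models} applies to $\cY_\theta$ and gives (2). It also gives (3), since a positive power of $\cL'_\theta$ is the GIT polarisation.

Assume (3). Let $N=\Phi(\cF)$ be a $\theta$-semistable point of $\Rep_\Delta$ over $o$. Suppose that $N$ is semistable but not stable for some real $\eta\in wC$. Then it has at least two stable factors, and since $\delta_0=1$ one of them vanishes at $0$. This contradicts Lemma~\ref{bricks}. So the set of $\eta\in wC$ for which $N$ is semistable is both closed and open, and hence is all of $wC$. In particular $N$ is $\theta$-stable. Since $\kappa=w\kappa$ lies in the closure of $wC$, it is also $\kappa$-semistable.

By Lemma~\ref{sheaves}(2), $\cF\otimes\omega\cong\cF$. By Lemma~\ref{submersion}, $\partial_N$ is surjective, so $\Rep_\Delta\to\Delta$ is smooth at $N$. On the stable locus the quotient map is a principal $G/\C^*$-bundle. Thus $\phi_\theta$ is smooth at every point over $o$, and (1) follows by properness.

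For $\theta\in wC$, the element attached to $\cY_\theta$ by Proposition~\ref{models} is $w$. By Lemma~\ref{fibres} that proposition applies to every simultaneous resolution, which proves the last statement.
\end{proof}

\begin{example}
For $\frac1r(1,1)$ with $r\geq3$, the group $W$ is trivial, so $\phi_\theta$ is smooth only when $\theta_1>0$. For $r=3$, the singular fibre that appears when $\theta_1<0$ is computed at the end of \cite{M1}. In general the cones $wC$ are dense in the space of parameters only for Kleinian singularities, since $\kappa$ lies in the closure of each of them.
\end{example}

\subsection{Quotient Singularities}\label{groups}
Let $H\leq\GL(2,\C)$ be a nontrivial small finite group, and let $X$ be the completion of $\C^2/H$. By \cite{Wu,We}, $A$ is the completion of the graded algebra $(\C[x,y]\otimes\End(U))^H$, where $U$ is the sum of the irreducible special representations, including the trivial one. Its degree zero part is $\bigoplus\C e_i$. So the arrows and relations can be chosen homogeneous of positive degree, and then the relations lie in $\C Q$.

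\begin{cor}\label{quotient}
With these choices, $\Rep_\Delta$ is the closed subscheme of $\Rep(\C Q,\delta)$ on which the essential loops are scalar matrices and the other essential relations vanish. The morphism $\pi$ is flat, and $\pi^{-1}(0)\cong\C^2/H$. Furthermore $\cY_\theta\to\cX$ is a simultaneous resolution if and only if $\theta\in\bigcup_{w\in W}wC$.
\end{cor}
\begin{proof}
The minimal resolution of a quotient singularity has no equisingular deformations, and $h^1(T_Y)=\sum(b_i-1)$; see \cite{La,BR}. So $\ell=0$ by \eqref{ell}, which gives the first claim.

Give $\lambda_\rho$ the degree of $r_\rho$. Then $\C^*$ acts compatibly on $\cY_\theta$, $\cX$ and $\Delta$, and contracts $\cX$ to $o$. The translates of any neighbourhood of $o$ cover $\cX$, so the flatness in Theorem~\ref{main1} and the equivalences in Theorem~\ref{main3} hold globally. Finally, $\psi$ is the completion of a graded map $\C[\pi^{-1}(0)]\to\C[x,y]^H$, which is therefore an isomorphism.
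\end{proof}

\begin{example}\label{known}
For a cyclic quotient, $\delta=(1,\dots,1)$ and $q=0$. Every $1\times1$ matrix is scalar, so $\Rep_\Delta=\Rep(\C Q,\delta)$, as in \cite{M1}. For $H\leq\mathrm{SL}(2,\C)$, the preprojective relations give the construction of \cite{Kr,CS}. For the determinantal singularities of \cite{M2}, $\delta=(1,\dots,1)$ and $q=1$. The unique essential relation which is not a loop is the canonical relation retained there.
\end{example}

\begin{example}
Consider a $(-2)$-curve $E_c$ meeting three curves $E_1,E_2,E_3$, where $(b_1,b_2,b_3)$ is $(2,2,b)$, $(2,3,3)$, $(2,3,4)$ or $(2,3,5)$. These are quotients of dihedral, tetrahedral, octahedral and icosahedral type. Here $\delta_c=2$, and all other $\delta_j=1$. The quiver has arrows $a_j\colon j\to c$ and $a_j^*\colon c\to j$ for $0\leq j\leq3$, together with $b_j-2$ arrows from $j$ to $0$ for $1\leq j\leq3$. Since $q=0$, only the loop at $c$ imposes a condition.

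Write this relation as $\sum_ja_j^*x_j$. The coefficient of $a_j$ in $x_j$ is given by the Yoneda pairing of $\Ext^1(S_c,S_j)$ with $\Ext^1(S_j,S_c)$, which is perfect by Serre duality. So we may take the $x_j$ as the arrows $a_j$. In all these cases, the Artin component and its simultaneous resolutions are therefore the GIT quotients of the intersection of three quadrics
\[
\bigl\{\,a_0^*a_0+a_1^*a_1+a_2^*a_2+a_3^*a_3\in\C\cdot\mathrm{Id}_2\,\bigr\}\subset\Rep(\C Q,\delta).
\]
\end{example}

\end{document}
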